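\documentclass{article}
\usepackage{amsmath,amssymb}
\def\av#1{\langle #1\rangle}
\def\Li{\mathrm{Li}}
\def\Lip{\operatorname{Lip}}
\def\osc{\operatorname{osc}}
\def\cZ{\mathcal Z}\def\cP{\mathcal P}\def\cT{\mathcal T}
\def\cG{\mathcal G}\def\cF{\mathcal F}
\def\dy{\frac{dy}{2\pi}}

\title{Exact amplitude of the free energy distribution of a directed polymer on a cylinder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a continuum directed polymer of length $t$ on a cylinder of circumference $L$, the moments of the partition function behave as $\av{Z^n}\simeq A(n)e^{-tE(n)}$ for every real $n$. We calculate the amplitude $A(n)$ at arbitrary $L$. For all negative $n$ and in a neighbourhood of $n=0$, it is given by the inverse of a Fredholm determinant. This yields the probability density of the free energy up to a factor $1+O(1/t)$, and all its cumulants up to exponentially small terms, for point and stationary initial conditions. For large $L$ and any real value of $n\sqrt L$, the amplitude converges to the function known for the totally asymmetric exclusion process. The proof uses a chain of Brownian bridges and the quantum Toda lattice, and involves no continuation from integer $n$.
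\end{abstract}

\section{Introduction}

A directed polymer on a cylinder is one of the few disordered systems whose free energy distribution can be studied at any size and any temperature. Its partition function between the points $(0,0)$ and $(x,t)$ solves the It\^o equation
\begin{equation}\label{she}
\partial_tZ=\tfrac12\partial_x^2Z+\eta Z,\qquad Z(x,0)=\delta(x),\qquad x\equiv x+L,
\end{equation}
where $\eta$ is a unit space-time white noise. Then $\ln Z$ solves the Kardar-Parisi-Zhang (KPZ) equation \cite{KPZ}. For a noise of variance $\gamma$, the partition function is $\gamma Z(\gamma x,\gamma^2t)$ on a ring of length $\gamma L$, so $L$ is the only parameter.

Brunet and Derrida \cite{BD} used replicas to expand the energy $E(n)=-\lim t^{-1}\ln\av{Z^n}$ in powers of $n$. For $n\sim L^{-1/2}$ they found the scaling function of the exclusion process \cite{DL}. Their calculation requires choosing one solution of a difference equation at each order, and they asked for a derivation without replicas. Barraquand and Le Doussal \cite{BLD} later obtained a closed integral equation for the energy, on an interval and on a ring, as a formal limit of equations for the exclusion process \cite{Pro10}. The replica calculation has also been extended to two non-crossing polymers \cite{DLLD}. Gu and Komorowski proved a central limit theorem for $\ln Z$ \cite{GK}.

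These works concern the terms proportional to $t$. The energy gives only the logarithm of the probability distribution, and it does not see the initial condition. The next term, an amplitude independent of $t$, has been calculated for the totally asymmetric exclusion process, which corresponds to $L=\infty$. There the whole relaxation is known \cite{Pro16,BL}, and the amplitude was studied in \cite{MP,Pro24}. For (\ref{she}) at finite $L$, it follows from Gaudin's norm formula \cite{Gaudin} when $n$ is a positive integer. We know of no formula for other $n$, and these corrections are explicitly left aside in \cite{BLD}.

Our goal is to calculate this amplitude. We first show that
\begin{equation}\label{moments}
\av{Z^n(x,t)}=A(n)\,e^{-tE(n)}\big[1+O(e^{-\delta t})\big]
\end{equation}
uniformly in a complex neighbourhood of any real $n$, for some $\delta>0$. The functions $E$ and $A>0$ are analytic on the whole real axis. To express them, let $\psi=\Gamma'/\Gamma$ and
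\[
V(y)=\psi(1+iy)+\psi(1-iy).
\]
Convolutions, integral operators and Fourier transforms in the variable $y$ always use the measure $dy/2\pi$. Thus $\hat U(s)=\int\dy e^{isy}U(y)$. Define an even function $U(y)$ and a number $\zeta$ by
\begin{equation}\label{nlie}
U(y)=-\ln\Big[1-\zeta\,e^{-Ly^2/2-V*U(y)}\Big],\qquad \int\dy\,U(y)=n .
\end{equation}
These equations have a solution which vanishes at $n=0$ and is analytic on an interval $-\infty<n<n_*$, with $n_*=n_*(L)>0$. For $n<0$ it is unique. Our main result is that, on any such interval,
\begin{equation}\label{main}
\boxed{\;A(n)=\frac{n}{\Gamma(1-n)\,\Delta}\,
\exp\int_0^\infty\frac{s\,\hat U(s)^2}{1-e^{-s}}\,ds\;}
\end{equation}
where
\begin{equation}\label{Delta}
\Delta=\frac{\partial}{\partial a}\det\big[1+(V+a)\vartheta\big],\qquad \vartheta=e^U-1 .
\end{equation}
This is the Fredholm determinant of the kernel $(V(y-y')+a)\vartheta(y')$, which is an affine function of $a$. For the stationary initial condition, where $\ln Z(x,0)$ is a Brownian bridge, the amplitude is $\lambda(n)A(n)$ with
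\begin{equation}\label{lambda}
\lambda(n)=\frac{n\sqrt{2\pi L}}{\zeta\,\Gamma(1-n)} .
\end{equation}
We also need the energy, and we prove that
\begin{equation}\label{energy}
E(n)=\frac n{24}+\frac12\int\dy\,y^2U(y).
\end{equation}
Equations (\ref{nlie}, \ref{energy}) are the ring version of the prediction of \cite{BLD}. The new formulas are (\ref{main}--\ref{lambda}).

As a consequence, the probability density $P_t(h)$ of $\ln Z(x,t)$ satisfies
\begin{equation}\label{density}
P_t\big(-tE'(n)\big)=\frac{A(n)}{\sqrt{2\pi t\,|E''(n)|}}\;e^{-t[E(n)-nE'(n)]}\,\big[1+O(1/t)\big],
\end{equation}
where $-E'(n)$ takes every real value exactly once.

Finally, when $L\to\infty$ with $\tilde n=n\sqrt{2\pi L}$ fixed,
\begin{equation}\label{scaling}
A\to\frac{\Li_{3/2}(\zeta)}{\Li_{1/2}(\zeta)}
\exp\int_0^\zeta\frac{\Li_{1/2}(z)^2}{2\pi z}\,dz,
\qquad \tilde n=\Li_{3/2}(\zeta),
\end{equation}
where $\Li_r(\zeta)=\sum_{k\ge1}\zeta^k/k^r$. This holds for every real $\tilde n$, the right hand side being continued analytically in $\tilde n$. It is the amplitude of the exclusion process \cite{Pro16,MP}. The universality observed in \cite{BD} therefore extends to the prefactor of the distribution.

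Section \ref{chain} expresses $A$ through a chain of Brownian bridges. In section \ref{toda} we let $n$ vary slowly along the chain, which makes it solvable, and we obtain (\ref{main}, \ref{lambda}). Section \ref{distribution} gives (\ref{energy}, \ref{density}) and the first cumulants, and section \ref{large} establishes (\ref{scaling}). The more technical steps are in the appendices.

\section{A chain of Brownian bridges}\label{chain}

Let $\cZ_t$ be the propagator of (\ref{she}), acting on positive measures $f$ on the ring. We write $(g,f)=\int gf$ and $|f|=(1,f)$. The letters $b,b',b_1,b_2,\dots$ denote independent standard Brownian bridges on $[0,L]$, vanishing at both ends.

The spatial mean of the noise, integrated over time, is a Brownian motion $W_t$ of variance $t/L$. By It\^o's formula,
\begin{equation}\label{zero}
\cZ_t=e^{W_t-t/2L}\,\tilde\cZ_t,\qquad\text{with $\tilde\cZ$ independent of $W$.}
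\end{equation}
We use two known properties of (\ref{she}).

\medskip\noindent
(a) The kernel $\cZ_t(x,y)$ is continuous and has the same law as its transpose. Its maximum and the inverse of its minimum have moments of all orders, locally uniformly in $t>0$ \cite{GK}.

\medskip\noindent
(b) Let $e^{h_t}=\cZ_te^b$, and let $\bar h_t$ be the spatial mean of $h_t$. Then $u_t=\partial_xh_t$ is the stationary energy solution of the stochastic Burgers equation, which is unique in law. Moreover, with convergence in mean square,
\begin{equation}\label{drift}
\bar h_t-\bar h_0=vt+W_t+\lim_{K\to\infty}\int_0^tY_K(u_s)\,ds .
\end{equation}
Here $Y_K(u)$ is $\frac1{2L}\int(\theta_K*u)^2dx$ minus its average, and $\theta_K$ is a smooth even approximation of $\delta(x)$. See \cite{GP}, section 2 and the appendix on the periodic case. The mean velocity is $v=-\frac1{24}-\frac1{2L}$ \cite{BGK}.

\medskip
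The definition of energy solutions is invariant under $u_s\to-u_{t-s}$, and $Y_K$ is even. By (b), the processes $h_s$ and $-h_{t-s}$ on $[0,t]$ therefore have the same law, up to a global additive constant. In particular, if $F$ and $F'$ are homogeneous of degree $n$,
\begin{equation}\label{reversal}
\av{F(e^{-h_0})F'(e^{h_t})}=\av{F'(e^{-h_0})F(e^{h_t})} .
\end{equation}

Consider any random positive continuous kernel $G$ with the moment bounds of (a). It defines an operator $\cG F(f)=\av{F(Gf)}$ on the functions $F$ which are homogeneous of degree $n$ and Lipschitz, in total variation, on probability measures. Appendix \ref{appA} shows that
\begin{equation}\label{gap}
\cG^NF=\Lambda^N\big[\nu(F)\,\Phi+O(e^{-\delta N}\|F\|)\big].
\end{equation}
For real $n$, the eigenvalue $\Lambda$ and the linear form $\nu$ are positive, and $\Phi(f)/|f|^n$ is bounded above and below. The expansion is uniform and analytic in $n$ near each real point.

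We apply this to $G=\cZ_1$, and we call $\cP_t$ the operator associated with $\cZ_t$. For $s\ge1$, $\cP_s$ commutes with $\cP_1$, so it multiplies $\Phi$ and $\nu$ by a scalar. This scalar is multiplicative and locally bounded in $s$, hence of the form $e^{-sE}$. Write $t=N+s+1$ with $1\le s\le2$, and apply (\ref{gap}) to $\cP_sF_g$, where $F_g(f)=\av{(g,\cZ_1f)^n}$. We get, uniformly over probability measures $f$ and $g$,
\begin{equation}\label{general}
\av{(g,\cZ_tf)^n}=e^{-tE}\big[\Phi(f)\tilde\Phi(g)+O(e^{-\delta t})\big].
\end{equation}
The left hand side is symmetric in $f$ and $g$, so we can normalise $\Phi$ in such a way that $\tilde\Phi=\Phi$. Then $\nu((g,\cdot)^n)=\Phi(g)$ for every positive continuous $g$. By translation invariance, this proves (\ref{moments}) with $A=\Phi(\delta_0)^2$.

Now take the kernel of rank one $G(x,y)=e^{b(x)-b(y)}$. Its operator is
\[
\cT F(f)=\av{F(e^b)\,(e^{-b},f)^n}.
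\]
It commutes with $\cP_t$. Indeed, the symmetry in (a) and then (\ref{reversal}) give
\begin{align*}
\cP_t\cT F(f)&=\av{F(e^b)(e^{-b},\cZ_tf)^n}=\av{F(e^b)(f,\cZ_te^{-b})^n}\\
&=\av{F(\cZ_te^b)(f,e^{-b})^n}=\cT\cP_tF(f).
\end{align*}
The leading spectral projections of $\cT$ and $\cP_1$ thus commute. They have rank one and their product is non-zero by positivity, so they coincide. Call $\lambda(n)$ the leading eigenvalue of $\cT$. Since $b(0)=0$, the relations $\cT\Phi(\delta_0)=\lambda\Phi(\delta_0)$ and $\nu(\cT\Phi)=\lambda$ read
\begin{equation}\label{norm}
\av{\Phi(e^b)}=\lambda\,\Phi(\delta_0),\qquad \av{\Phi(e^b)\Phi(e^{-b})}=\lambda .
\end{equation}
With (\ref{general}), the first one shows that the stationary amplitude is $\lambda A$.

Lastly, apply (\ref{gap}) to $\cT^{N-1}F(\delta_0)$ with $F(f)=\av{(e^{-b},f)^n}$, for which $\nu(F)=\lambda\Phi(\delta_0)$. We obtain
\begin{equation}\label{chi}
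\av{e^{n(\xi_1+\dots+\xi_{N-1})}}=\lambda^N\big[A+O(e^{-\delta N})\big],
\qquad \xi_j=\ln\int_0^Le^{b_j-b_{j+1}}dx .
\end{equation}
The polymer and the chain of $N$ bridges have different exponential rates, but the same amplitude.

A chain of this kind, with $\xi_j$ replaced by $\max(b_j-b_{j+1})$, was derived perturbatively for the exclusion process by Mallick and Prolhac \cite{MP}. The operator $\cT$ plays the role of the commuting transfer matrices of \cite{LP}.

\section{Solution of the chain using the quantum Toda lattice}\label{toda}

Instead of (\ref{chi}), we consider for $\epsilon>0$
\begin{equation}
R_N=\Big\langle\exp\Big(-\epsilon\sum_{j=1}^{N-1}j\,\xi_j\Big)\Big\rangle,\qquad R_0=R_1=1 .
\end{equation}
We shall see that $R_N$ contains both $\lambda$ and $A$, and that it is given by an explicit integral.

\subsection{Expansion in cumulants}

Each $\xi_j$ depends only on $b_j$ and $b_{j+1}$. A joint cumulant of the $\xi_j$ therefore vanishes unless its indices fill an interval. Call $\alpha=(\alpha_1,\dots,\alpha_k)$ a pattern if its set of values is $\{0,\dots,d\}$ for some $d$, and let $C(\alpha)$ be the joint cumulant of $\xi_{j+\alpha_1},\dots,\xi_{j+\alpha_k}$. For large $N$, a pattern has $N-1-d$ positions in the chain. So (\ref{chi}) gives
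\begin{equation}\label{patterns}
\lambda_k\equiv\partial_n^k\ln\lambda\big|_{0}=\sum_\alpha C(\alpha),\qquad
a_k\equiv\partial_n^k\ln A\big|_{0}=-\sum_\alpha(d+1)\,C(\alpha).
\end{equation}

In $\ln R_N$, the same pattern contributes $(-\epsilon)^kC(\alpha)/k!$ times the sum of $\prod_i(j+\alpha_i)$ over $1\le j\le N-1-d$. This product vanishes for $-d\le j\le0$. For \emph{every} $N\ge0$, the sum is thus equal to the polynomial without constant term
\[
\sum_{j=-d}^{N-1-d}\ \prod_{i=1}^k(j+\alpha_i)=\frac{N^{k+1}}{k+1}+\Big(\bar\alpha-d-\frac12\Big)N^k+\dots,
\]
where $\bar\alpha$ is the mean of the $\alpha_i$. Reversing the order of the bridges and changing their signs reverses the sequence $\xi_j$. Hence $C(\alpha)$ is invariant under $\alpha_i\to d-\alpha_i$, and $\bar\alpha$ may be replaced by $d/2$. Comparing with (\ref{patterns}), we find that for each $N\ge0$, as Taylor series in $\epsilon$,
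\begin{equation}\label{ramp}
\ln\Big[R_N\prod_{j=1}^N\Gamma(1+j\epsilon)\Big]=\frac1\epsilon S_0(N\epsilon)+S_1(N\epsilon)+\epsilon S_2(N\epsilon)+\dots
\end{equation}
The $S_g$ are power series independent of $N$ which vanish at the origin, and
\begin{equation}\label{S01}
S_0(p)=\int_0^p\ln\big[\Gamma(1+s)\lambda(-s)\big]ds,\qquad
S_1(p)=\tfrac12\ln\big[\Gamma(1+p)A(-p)\big].
\end{equation}
The $\Gamma$ functions, included for later use, were expanded with $\sum_{j\le N}j^k=\frac{N^{k+1}}{k+1}+\frac12N^k+\dots$

\subsection{An integral for $R_N$}

The open Toda lattice has the Hamiltonian
\[
H=-\frac12\sum_{j=1}^N\partial_{X_j}^2+\sum_{j=1}^{N-1}e^{X_j-X_{j+1}} .
\]
Its eigenfunctions are the Whittaker functions $\Psi_y(X)$, $y\in\mathbb R^N$. We need two classical facts about them \cite{OC,Stade}. With $y_{jk}=y_j-y_k$, the Plancherel theorem gives the heat kernel
\begin{equation}\label{planch}
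e^{-LH}(X,X)=\frac1{N!}\int\prod_j\frac{dy_j}{2\pi}e^{-Ly_j^2/2}\;
\frac{|\Psi_y(X)|^2}{\prod_{j\ne k}\Gamma(iy_{jk})},
\end{equation}
and Stade's identity states that
\begin{equation}\label{stade}
\int d^NX\;e^{\epsilon\sum_jX_j-e^{X_N}}|\Psi_y(X)|^2=\prod_{j,k}\Gamma(\epsilon+iy_{jk}).
\end{equation}

Let $I_N$ be the integral of (\ref{planch}) against the weight in (\ref{stade}), and $I_0=1$. Put $r_j=X_j-X_{j+1}$. By the Feynman-Kac formula, the heat kernel equals $(2\pi L)^{-N/2}\av{\exp(-\sum_je^{r_j+\xi_j})}$. Since $\sum_jX_j=NX_N+\sum_jjr_j$, the integrals over $X_N$ and the $r_j$ factorise:
\begin{equation}\label{I1}
I_N=\frac{1}{N!\,(\epsilon\sqrt{2\pi L})^N}\;R_N\prod_{j=1}^N\Gamma(1+j\epsilon).
\end{equation}
On the other hand, (\ref{stade}), the relation $\Gamma(1+x)=x\Gamma(x)$ and Cauchy's determinant give
\begin{equation}\label{I2}
I_N=\frac1{N!}\int\prod_j\frac{dy_j}{2\pi}e^{-Ly_j^2/2}\;
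\det\Big[\frac1{\epsilon+iy_{jk}}\Big]\exp\Big[\frac\epsilon2\sum_{j,k}V_\epsilon(y_{jk})\Big],
\end{equation}
where
\[
V_\epsilon(y)=\frac1\epsilon\ln\Big|\frac{\Gamma(1+\epsilon+iy)}{\Gamma(1+iy)}\Big|^2=V(y)+\frac\epsilon2\tilde V(y)+O(\epsilon^2),
\]
\begin{equation}\label{Vtilde}
\tilde V(y)=\psi'(1+iy)+\psi'(1-iy)=2\int_0^\infty\frac{s\cos sy}{e^s-1}\,ds .
\end{equation}
All the integrands are positive, so the order of integration does not matter.

\subsection{Expansion in powers of $\epsilon$}

We now expand $\ln\sum_Nz^NI_N$ in powers of $\epsilon$, once from (\ref{I1}) and once from (\ref{I2}). We treat it as a formal series in $z$, so each coefficient involves finitely many $I_N$. Integrals like (\ref{I2}) occur in gauge theory, where this Mayer expansion was used at leading order in \cite{NS} and at the next order in \cite{BF}.

Both calculations follow one rule. Let $\{\cdot\}$ be an unnormalised average over a variable $\rho$, which is a number or a measure. Suppose that its cumulants are generated by
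\[
\ln\{e^{(\phi,\rho)/\epsilon}\}=\Omega(\phi)/\epsilon,\qquad\Omega=\Omega_0+\epsilon\Omega_1+\dots,
\]
where $\Omega$ vanishes at $z=0$. Let $S=S_0+\epsilon S_1+\dots$ be a series in $\rho$ without constant term, such that $S_0$ has no linear term. Then
\begin{align}
\ln\{e^{S(\rho)/\epsilon}\}&=\cF_0/\epsilon+\cF_1+O(\epsilon),\nonumber\\
\cF_0&=\Omega_0(\phi)+S_0(\rho)-(\phi,\rho),\label{loop}\\
\cF_1&=\Omega_1(\phi)+S_1(\rho)-\tfrac12\ln\det\big[1-S_0''(\rho)\,\Omega_0''(\phi)\big],\nonumber
\end{align}
where $\rho$ and $\phi$ on the right are the series in $z$ which solve $\rho=\Omega_0'(\phi)$ and $\phi=S_0'(\rho)$.

To see this, expand the exponential and express moments through cumulants. The logarithm is a sum over connected bipartite graphs. A vertex of degree $d$ carries $\Omega^{(d)}(0)/\epsilon$ or $S^{(d)}(0)/\epsilon$, and an edge carries $\epsilon$. By our assumptions, finitely many graphs contribute to each order in $z$ and $\epsilon$, and a graph with $l$ independent cycles starts at order $\epsilon^{l-1}$.

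The three terms of $\cF_0$ count the trees with a marked $\Omega$-vertex, a marked $S$-vertex and a marked edge. A tree has one more vertex than edges, so it is counted once. The first two terms of $\cF_1$ count the trees in which one vertex is taken at the next order in $\epsilon$. The graphs with one cycle give $\sum_m\frac1{2m}\operatorname{Tr}(S_0''\Omega_0'')^m$, which is the last term. This proves (\ref{loop}).

\medskip
For (\ref{I1}), we take $\rho=N\epsilon$, $\Omega=ze^\phi/\sqrt{2\pi L}$ and the series $S$ of (\ref{ramp}). By (\ref{S01}), the solution $\rho=p$ satisfies
\begin{equation}\label{first}
p=\frac{z\,\Gamma(1+p)\lambda(-p)}{\sqrt{2\pi L}} .
\end{equation}
Here $\Omega_0''=p$ and $1-pS_0''=d\ln z/d\ln p$. Therefore
\begin{equation}\label{firstF}
z\partial_z\cF_0=p,\qquad
2\cF_1=\ln\big[\Gamma(1+p)A(-p)\big]-\ln\frac{d\ln z}{d\ln p}.
\end{equation}

For (\ref{I2}), we take $\rho=\epsilon\sum_j\delta_{y_j}$ and $S=\frac12\iint V_\epsilon(y-y')\rho(dy)\rho(dy')$. The average contains the Gaussian weights and the determinant. Appendix \ref{appB} shows that the rule applies, with
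\begin{equation}\label{Omega}
\Omega_0=-\int\dy\,\Li_2\big(-ze^{-Ly^2/2+\phi}\big),\qquad
\Omega_1=\frac12\int_0^\infty s\,\hat\ell(s)^2ds .
\end{equation}
Here $\ell=\ln(1+ze^{-Ly^2/2+\phi})$, and $\Omega_1$ is written for even $\phi$. The equations for $\rho$ and $\phi$ become $\rho(dy)=\ell\,dy/2\pi$ and $\phi=V*\ell$. We also have $\Omega_0''=1-e^{-\ell}$ and, by (\ref{Vtilde}), $S_1=\frac12\int_0^\infty s\hat\ell^2/(e^s-1)\,ds$. Therefore
\begin{equation}\label{secondF}
z\partial_z\cF_0=\int\dy\,\ell,\qquad
2\cF_1=\int_0^\infty\frac{s\,\hat\ell(s)^2}{1-e^{-s}}ds-\ln\det\big[1-V(1-e^{-\ell})\big].
\end{equation}

We now equate (\ref{firstF}) and (\ref{secondF}), and set $n=-p$, $\zeta=-z$, $U=-\ell$. The terms $\cF_0$ give (\ref{nlie}), and (\ref{first}) becomes (\ref{lambda}). Differentiating (\ref{nlie}) gives $\zeta\partial_\zeta U=(1+\vartheta V)^{-1}\vartheta$. Since $a$ enters (\ref{Delta}) through a kernel of rank one, it follows that
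\begin{equation}\label{border}
\Delta=\det(1+V\vartheta)\;\zeta\frac{dn}{d\zeta}.
\end{equation}
The equality of the terms $\cF_1$ is then exactly (\ref{main}).

So far, (\ref{main}) and (\ref{lambda}) are identities between Taylor series at $n=0$. But $A$ and $\lambda$ are analytic on the real axis by section \ref{chain}, and $\zeta$, $U$, $\Delta$ are analytic for $n<n_*$ by appendix \ref{appC}. After clearing denominators, both identities extend to all $n<n_*$.

\section{The distribution and its first cumulants}\label{distribution}

The rates of the polymer and of the chain are related, for all real $n$, by
\begin{equation}\label{FH}
-E'(n)=v+\partial_L\ln\lambda(n),
\end{equation}
as shown in appendix \ref{appD}. By (\ref{lambda}), this means $E'=\frac1{24}+\partial_L\ln\zeta$ at fixed $n$. On the other hand, $\cF_0$ is stationary in $\rho$ and $\phi$, so (\ref{Omega}) gives
\[
d(\cF_0+n\ln\zeta)=\ln\zeta\;dn+\Big(\frac12\int\dy\,y^2U\Big)dL .
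\]
Equating the cross derivatives and using $E(0)=0$, we get (\ref{energy}) near $n=0$, and then for $n<n_*$ by analyticity.

To obtain the density, note from (\ref{zero}) that $\ln Z$ contains an independent Gaussian term of variance $t/L$. Hence $-E''\ge1/L$, so that $-E'$ is a bijection of the real axis. For the same reason,
\[
|\av{Z^{n+i\omega}}|\le e^{-t\omega^2/2L}\av{Z^n}\qquad(n,\omega\text{ real}).
\]
Consider the inversion formula $P_t(h)=\int\frac{d\omega}{2\pi}e^{-(n+i\omega)h}\av{Z^{n+i\omega}}$. By this bound, only a small fixed interval around $\omega=0$ contributes, up to exponentially small relative terms. There (\ref{moments}) applies. For $h=-tE'(n)$, the point $\omega=0$ is a non-degenerate saddle point, and Laplace's method gives (\ref{density}).

Since (\ref{moments}) is uniform near $n=0$, it also implies
\[
\av{\ln^kZ}_c=-t\,E^{(k)}(0)+a_k+O(e^{-\delta t}).
\]
For the stationary initial condition, $a_k$ is replaced by $a_k+\lambda_k$. To write the first terms, let a bar denote the average over independent centred Gaussian variables $y,y'$ of variance $1/L$, and put
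\[
k(y)=\av{V(y-y')}_{y'}-\sqrt{\pi L/2}\;e^{-Ly^2/2}.
\]
Iterating (\ref{nlie}) gives
\[
\ln\frac{\zeta}{n\sqrt{2\pi L}}=\bar k\,n+\Big[\frac{\pi L}{12\sqrt3}-\frac32\big(\overline{k^2}-\bar k^2\big)\Big]n^2+O(n^3).
\]
With $\gamma_E$ the Euler constant, (\ref{main}) and (\ref{border}) then give
\begin{align}
a_1&=\bar k+\gamma_E=-\frac{\sqrt{\pi L}}2-\gamma_E+2\int_0^\infty\frac{1-e^{-s^2/L}}{e^s-1}\,ds,\\
a_2&=L+\frac{\pi L}{3\sqrt3}+2\gamma_E\sqrt{\pi L}-\frac{\pi^2}6
+\overline{(V^2+\tilde V)(y-y')}+5\bar k^2-6\overline{k^2}.
\end{align}

These expressions can be compared with known ones. For large $L$, $a_2/L$ tends to $1+\frac{5\pi}4-\frac{8\pi}{3\sqrt3}$, the value found in \cite{MP}. Also, since $\lambda_1=-a_1$, equation (\ref{FH}) gives the variance per unit length
\[
-\partial_La_1=\frac1{L^2}\int_0^\infty s^2e^{-s^2/L}\coth\frac s2\;ds,
\]
which is the result of \cite{BD}.

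\section{The amplitude in the regime $L\to\infty$}\label{large}

Put $\kappa=L^{-1/2}$ and $y=\kappa x$. In terms of $\phi=V*U$, equation (\ref{nlie}) becomes
\begin{equation}\label{scaled}
\phi(x)=\kappa\int\frac{dx'}{2\pi}V\big(\kappa(x-x')\big)U(x'),\qquad
U=-\ln\big(1-\zeta e^{-x^2/2-\phi}\big).
\end{equation}
Let $\zeta$ stay in a small complex neighbourhood of a compact interval of $(-\infty,1)$ containing $0$. We have $|V(\kappa x)|\le C(1+|x|)$. So for small $\kappa$, (\ref{scaled}) is a contraction on a small ball for the norm $\sup|\phi(x)|/(1+|x|)$. Its solution is analytic in $\zeta$ and of order $\kappa$. Up to uniform errors $O(\kappa)$, we can therefore set $\phi=0$ and keep only the first term of the Fredholm series. This gives
\begin{equation}\label{limits}
\tilde n\to\Li_{3/2}(\zeta),\qquad
\sqrt{2\pi L}\,\Delta\to\Li_{1/2}(\zeta),\qquad
L^{3/2}\Big(E-\frac n{24}\Big)\to\frac{\Li_{5/2}(\zeta)}{2\sqrt{2\pi}} .
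\end{equation}
As $\Li_{3/2}'>0$ on $(-\infty,1)$, this solution is analytic in $n$, so (\ref{main}--\ref{energy}) do apply to it. The last limit in (\ref{limits}) is the scaling form of \cite{BD}.

The exponent in (\ref{main}) is
\begin{equation}\label{J}
\int_0^\infty s\,\hat U(s)^2ds+\frac12\int\dy\,U\,(\tilde V*U).
\end{equation}
The second term is $O(\kappa^2)$. The first is unchanged by the rescaling of $y$. For $|\zeta|<1$, we have $\hat U(s)\to\sum_k\zeta^ke^{-s^2/2k}/\sqrt{2\pi k^3}$ in the rescaled variable, so this term tends to
\[
\frac1{2\pi}\sum_{k,l\ge1}\frac{\zeta^{k+l}}{\sqrt{kl}\,(k+l)}=\int_0^\zeta\frac{\Li_{1/2}(z)^2}{2\pi z}\,dz .
\]
By analyticity, the limit is given by the same integral for all $\zeta<1$. This proves (\ref{scaling}), and $\lambda\to\tilde n/\zeta$, for $-\infty<\tilde n<\Li_{3/2}(1)$. Appendix \ref{appE} extends the limits of $A$, $\lambda$ and $E$ to the remaining values of $\tilde n$.

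In the same limit, $\xi_j/\sqrt L$ converges, with all its joint moments, to $\max(b_j-b_{j+1})$ for bridges on $[0,1]$. The Taylor coefficients of the logarithm of (\ref{scaling}) are thus given by (\ref{patterns}) for these maxima. This proves to all orders the agreement between the Brownian bridge expansion and the Bethe ansatz amplitude, which was checked to third order for this initial condition in \cite{MP}.

\section{Conclusion}

We have determined the long time moments of a directed polymer on a cylinder of any circumference, including their amplitude (\ref{main}). This gives the asymptotic density (\ref{density}) of the free energy and the constant term of each cumulant. For integer $n$, the amplitude is the squared value at coinciding points of the normalised ground state of $n$ bosons. The determinant $\Delta$ thus replaces Gaudin's determinant when the number of particles is not an integer.

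Some questions remain open. At fixed $L$, the formula (\ref{main}) is written for $n<n_*$. Beyond this, $A(n)$ is its analytic continuation, which we carried out explicitly only for large $L$ and $n\sim L^{-1/2}$. For other initial conditions, such as the flat one, (\ref{general}) holds but we have no closed expression for $\Phi$. Lastly, we always take $t\to\infty$ before $L\to\infty$. The regime $t\sim L^{3/2}$ would require the other eigenvectors of $\cT$.

\appendix
\numberwithin{equation}{section}

\section{Derivation of (\ref{gap})}\label{appA}

The argument adapts the theory of products of positive random matrices \cite{Hennion}. Let $n$ be real and $M=G_N\cdots G_1$ be a product of independent copies of $G$. Put $r_j=\max G_j/\min G_j$ and $\tau_j=(r_j-1)/(r_j+1)$. Let $f,f'$ be probability measures at total variation distance $D$, and let $\|F\|=\sup|F|+\Lip F$ on probability measures. Constants, including those implied by $\asymp$, do not depend on $N,f,f'$.

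Since $\min G_1\le G_1f\le\max G_1$,
\begin{equation}\label{A1}
\min G_1\le\frac{|Mf|}{|G_N\cdots G_21|}\le\max G_1 .
\end{equation}
So $c_N=\av{|Mf|^n}$ is independent of $f$ up to constant factors. It follows that $c_{N+N'}\asymp c_Nc_{N'}$, and hence that $c_N\asymp\Lambda^N$ for some $\Lambda>0$.

Next, $|\ln(G_1f/G_1f')|\le\min(r_1D,\ln r_1)$. This implies
\[
\big||Mf|^n-|Mf'|^n\big|\le|n|\,r_1^{1+|n|}D\,|Mf|^n .
\]
By Birkhoff's theorem \cite{Birkhoff}, $G_j$ contracts Hilbert's projective distance by a factor at most $\tau_j$. The normalised versions of $Mf$ and $Mf'$ are thus at total variation distance $D_N\le4r_1D\,\tau_2\cdots\tau_N$.

When all the kernels except $G_j$ are fixed, $|Mf|$ is a constant times a number between $\min G_j$ and $\max G_j$. The average over $G_j$ of $(1-\tau_j)|Mf|^n$ is therefore at least a fixed fraction $1-\beta>0$ of that of $|Mf|^n$. Using this for $j=N,\dots,2$ in turn, and then (\ref{A1}), we get
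\begin{equation}\label{A2}
\av{|Mf|^nD_N}\le C\Lambda^N\beta^ND .
\end{equation}
Consequently,
\begin{equation}\label{A3}
\Lip(\Lambda^{-N}\cG^NF)\le C\sup|F|+C\beta^N\Lip F .
\end{equation}

The Ces\`aro means of $\Lambda^{-N}\cG^N1$ are uniformly Lipschitz and bounded above and below. A subsequence converges on the separable set of measures with a density. As $Gf$ always has a density, dominated convergence shows that it converges everywhere, to a function $\Phi$ with $\cG\Phi=\Lambda\Phi$.

Consider the Markov operator $\Pi F=\cG(\Phi F)/(\Lambda\Phi)$. Its $N$-th power averages $F(Mf/|Mf|)$ with the weight $w(f)=\Lambda^{-N}\Phi(Mf)/\Phi(f)$, whose mean is one. By (\ref{A1}), $\av{\min(w(f),w(f'))}\ge\omega$ for a constant $\omega>0$. With (\ref{A2}, \ref{A3}), this gives for real $F$
\begin{align*}
\osc\Pi^NF&\le(1-\omega)\osc F+C\beta^N\Lip F,\\
\Lip\Pi^NF&\le C\osc F+C\beta^N\Lip F,
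\end{align*}
where $\osc=\sup-\inf$. For large $N$, $\Pi^N$ strictly contracts the seminorm $\osc+\frac\omega{2C}\Lip$. So $\Pi^NF$ converges exponentially to a constant, which is (\ref{gap}).

The moment bounds make $\cG$ an entire function of $n$ in operator norm. Analytic perturbation theory for a simple isolated eigenvalue then extends (\ref{gap}) to a complex neighbourhood of each real $n$.

\section{Derivation of (\ref{Omega})}\label{appB}

Let $f=ze^{-Ly^2/2+\phi}$. Decomposing the determinant in (\ref{I2}) into cycles gives
\[
\Omega=\epsilon\sum_{m\ge1}\frac{(-1)^{m-1}}m\int\prod_{j=1}^m\frac{dy_j}{2\pi}\,\frac{f(y_j)}{\epsilon+i(y_j-y_{j+1})},\qquad y_{m+1}=y_1 .
\]
Write each denominator as $\int_0^\infty e^{-s_j[\epsilon+i(y_j-y_{j+1})]}ds_j$ and integrate over a common translation of the $s_j$. With $s_0=s_m=0$, we get
\begin{equation}\label{B1}
\Omega=\sum_{m\ge1}\frac{(-1)^{m-1}}{m^2}\int ds_1\cdots ds_{m-1}\;
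e^{-\epsilon\sum_{j=1}^m(s_j-\min s)}\prod_{j=1}^m\hat f(s_{j-1}-s_j).
\end{equation}

The same calculation applies when $\prod_jf(y_j)$ is replaced by any Schwartz function, and to several cycles at once. It gives an asymptotic expansion to all orders in $\epsilon$. The function $V_\epsilon$ and its derivatives grow at most logarithmically, so every graph involves only Schwartz functions. Moreover, the Taylor remainder of order $\epsilon^M$ of the exponential in (\ref{I2}) is bounded by $\epsilon^M$ times a polynomial in the $y_j$, while the determinant lies between $0$ and $\epsilon^{-N}$. As $M$ is arbitrary, the graph expansion is the true asymptotic expansion of each coefficient of $z^N$.

At $\epsilon=0$, the integral in (\ref{B1}) is $\int\dy f^m$, which gives $\Omega_0$. At first order, cyclic symmetry lets us replace $\sum_j(s_j-\min s)$ by $-m\min s$. The weight is symmetric in the increments $s_j-s_{j-1}$. For any such weight, Kac's identity \cite{Kac} states that $-\min s$ has the same integral as $\sum_k\frac1k\max(-s_k,0)$. For even $f$, this integral is
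\[
\sum_{k=1}^{m-1}\frac1k\int_0^\infty s\,\widehat{f^k}(s)\widehat{f^{m-k}}(s)\,ds
=\frac m2\sum_{k=1}^{m-1}\int_0^\infty s\,\frac{\widehat{f^k}(s)}k\,\frac{\widehat{f^{m-k}}(s)}{m-k}\,ds .
\]
Multiplying by $(-1)^m/m$ and summing over $m$ gives $\Omega_1$.

\section{The solution of (\ref{nlie})}\label{appC}

We take as unknowns $\zeta$ and the even continuous function $\phi=V*U$, with the norm $\sup|\phi(y)|/(1+|y|)$. With $U=-\ln(1-\zeta e^{-Ly^2/2-\phi})$, the equations are $\phi-V*U=0$ and $\int\dy U=n$. They are analytic as long as the argument of the logarithm stays positive. The function $V$ is Lipschitz and grows logarithmically, so their linearisation is a compact perturbation of the identity. It is invertible at $\zeta=0$, $\phi=0$. The implicit function theorem gives an analytic solution near $n=0$.

For $n<0$, both $\zeta$ and $U$ are negative. The representation
\[
V(y)=-2\gamma_E+2\int_0^\infty\frac{1-\cos sy}{e^s-1}\,ds
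\]
shows that $\int g\,(V*g)\le0$ whenever $\int g=0$. If $g=U_1-U_2$ is the difference of two solutions with the same $n$, then
\[
\ln(e^{-U_1}-1)-\ln(e^{-U_2}-1)=\text{const}-V*g .
\]
Multiply by $g$ and integrate. The right hand side is non-negative, and the left hand side is negative unless $g=0$. So the solution is unique. The same argument applied to the linearised equation $g/\vartheta=\text{const}-V*g$, where $\vartheta<0$, shows that the linearisation is injective, hence invertible. The set of $n<0$ for which a solution exists is thus open, and the solution is analytic there.

This set is also closed in $(-\infty,0)$. Indeed $|\phi'|\le|n|\sup|V'|$. When $n$ stays in a compact subset, the condition $\int\dy U=n$ then confines $-\zeta e^{-\phi(0)}$ to a compact subset of $(0,\infty)$. The functions $U$ are equicontinuous with a common Gaussian bound, so a subsequence converges to a solution. Hence a solution exists for all $n<0$.

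Finally, $|V(y-y')|\le C(1+|y|)(1+|y'|)$ and $\vartheta$ has Gaussian decay. By Hadamard's inequality, the Fredholm series (\ref{Delta}) converges locally uniformly and is analytic in $n$. So is the exponent in (\ref{main}), since $U$ and $U'$ are analytic in $n$ with values in $L^2$.

\section{Derivation of (\ref{FH})}\label{appD}

Fix a real $n$, and let $\varphi(b)=\Phi(e^b)$. We tilt the stationary process of (b) by the square integrable density
\[
\lambda^{-1}e^{tE(n)}\,\Phi(e^{-h_0})\Phi(e^{h_t}),
\]
whose mean is one by (\ref{norm}). We write $\av{\cdot}_*$ for the tilted average, and we calculate $\av{\bar h_t-\bar h_0}_*$ in two ways.

For real $m$, the function $F_m(e^h)=\Phi(e^h)e^{(m-n)\bar h}$ is homogeneous of degree $m$. By (a), $\av{F_m(\cZ_1f)}\asymp|f|^m$, and so $\av{F_m(\cZ_tf)}\asymp|f|^me^{-tE(m)}$. It follows that
\[
t^{-1}\ln\av{e^{(m-n)(\bar h_t-\bar h_0)}}_*\to E(n)-E(m).
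\]
These functions of $m$ are convex and their limit is differentiable. Their derivatives at $m=n$ therefore converge, and $t^{-1}\av{\bar h_t-\bar h_0}_*\to-E'(n)$.

We can also use (\ref{drift}). By (\ref{zero}), $\av{W_t}_*=nt/L$. To find the tilted law of $u_s$, apply the eigenvalue equation on $[s,t]$, then time reversal and the eigenvalue equation on $[0,s]$. This law has the density $\varphi(b)\varphi(-b)/\lambda$ with respect to that of $\partial_xb$, for every $s$.

The equation $\lambda\varphi(b)=\av{(e^b,e^{-b'})^n\varphi(b')}_{b'}$ shows that $\varphi$ is differentiable. Its derivative in a direction $g$ is at most $|n|\varphi\sup|g|$ in absolute value. In terms of the real Fourier coefficients $u_k$ of $u$, which are independent unit Gaussians, $Y_K$ is a weighted sum of the $u_k^2-1$. Gaussian integration by parts replaces $u_k^2-1$ by $u_k\partial/\partial u_k$. Thus $Y_K$ acts as $1/2L$ times the derivative in the direction $\theta_K*\theta_K*b$, which converges uniformly to $b$. By dominated convergence,
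\begin{equation}\label{D1}
-E'(n)=v+\frac nL+\frac1{2L\lambda}\,\partial_\sigma\av{\varphi(\sigma b)\varphi(-\sigma b)}\Big|_{\sigma=1}.
\end{equation}

Consider the kernel $(e^{\sigma b},e^{-\sigma b'})^n$ on $L^2$ of the bridge measure. It is smooth in $\sigma$ and $n$ for the Hilbert-Schmidt norm. At $\sigma=1$, this operator and $\cT$ are the two products of the maps $F\mapsto F(e^b)$ and $\varphi\mapsto\av{\varphi(b)(e^{-b},\cdot)^n}$. They have the same non-zero spectrum, so $\lambda$ is a simple leading eigenvalue. Its right and left eigenvectors are $\varphi(b)$ and $\varphi(-b)$.

By Brownian scaling, the leading eigenvalue at general $\sigma$ is $\sigma^{-2n}\lambda(n,\sigma^2L)$. First order perturbation theory, with the normalisation (\ref{norm}), gives
\[
2L\partial_L\lambda-2n\lambda
=\lambda^{-1}\av{\varphi(-b)\,\partial_\sigma(e^{\sigma b},e^{-\sigma b'})^n\,\varphi(b')}
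=\partial_\sigma\av{\varphi(\sigma b)\varphi(-\sigma b)}
\]
at $\sigma=1$. Inserting this into (\ref{D1}) proves (\ref{FH}).

\section{The scaling regime beyond $\zeta=1$}\label{appE}

In (\ref{scaled}), we replace the parameter $\zeta$ by $q$, writing
\[
U=-\ln(1-e^{-w}),\qquad w(x)=\tfrac12(x^2+q^2)+\phi(x)-\phi(iq).
\]
Fix $M>0$ and let $-M\le q\le M$. We now take $\phi$ even, analytic in the strip $|\mathrm{Im}\,x|<M+2$, and small for the norm $\sup|\phi|/(1+|x|)$ in this strip. Then $w/(x^2+q^2)$ is close to $\frac12$.

Let $\mathcal C$ be a contour which runs just above the real axis and makes a narrow detour around the segment $[0,iM]$. Between the real axis and $\mathcal C$, the function $\vartheta=1/(e^w-1)$ can have poles only at $\pm iq$. For $q>0$ and $g$ analytic of polynomial growth,
\begin{equation}\label{E1}
\int_{\mathbb R}\frac{dx}{2\pi}\,\vartheta g=\int_{\mathcal C}\frac{dx}{2\pi}\,\vartheta g+\frac{i\,g(iq)}{w'(iq)} .
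\end{equation}
The right hand side continues to all $|q|\le M$, with at most a simple pole at $q=0$.

As $U'=-w'\vartheta$, an integration by parts puts every integral of $U$ in the form (\ref{E1}), with a factor $w'$ in $g$ which cancels this pole. So (\ref{scaled}) continues analytically in $q$, and for small $\kappa$ it is still a contraction. Its solution $\phi=O(\kappa)$ is analytic in $q$ near $[-M,M]$. The same is true of $\zeta$, of $\tilde n$, of the integral in (\ref{energy}) and of the second term of (\ref{J}). A Fredholm determinant is affine in the weight of an atom of the measure, so $q\Delta/\kappa$ is analytic too.

For the first term of (\ref{J}), we have $s\hat U(s)=\int e^{isx}\mu(dx)$. Here $\mu$ is the sum of a unit mass at $iq$ and of the measure $w'\vartheta\,dx/2\pi i$ on $\mathcal C$, and its total mass is zero. For $q>0$, Frullani's integral gives
\[
\int_0^\infty s\hat U^2ds=-\iint\mu(dx)\mu(dx')\ln[-i(x+x')]=-\ln(2q)+\text{(analytic in $q$)}.
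\]
The remainder is analytic for all $|q|\le M$, because $\mathcal C$ avoids the cut of $\ln(q-ix)$. The factors $1/q$ thus cancel between the numerator and the denominator of (\ref{main}). All these analytic functions converge uniformly as $\kappa\to0$.

At $\kappa=0$ we have $q\Delta/\kappa=-(2\pi)^{-1/2}d\tilde n/dq$. For $q>0$ this equals $q\int_{\mathbb R}\vartheta\,dx/2\pi$, which lies in $(0,1)$ because $0<\vartheta<2/(x^2+q^2)$. By (\ref{E1}), its values at $q$ and $-q$ add up to $2$. It is therefore positive for all $q$, and $\tilde n\to+\infty$ as $q\to-\infty$.

For large $L$, the continued right hand sides of (\ref{main}, \ref{lambda}, \ref{energy}) are thus analytic functions of the real variable $\tilde n$ along $|q|\le M$. On an interval of positive $q$ they are equal to $A$, $\lambda$ and $E$, by section \ref{large}. These three functions are analytic on the whole real axis, so the equality persists for all $|q|\le M$. Since $M$ is arbitrary, (\ref{scaling}) holds for every real $\tilde n$.

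\end{document}
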